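\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\epsilon}
\newcommand{\g}{\mathbf g}
\newcommand{\h}{\mathbf h}
\newcommand{\gs}{\gamma_{\mathrm{str}}}
\newcommand{\dist}{\operatorname{dist}}

\title{A branched polymer transition for many Ising models\\ on a random planar map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p\in\mathbb N$ and let $G_n$ be a cubic planar map with $2n$ vertices, sampled with probability proportional to the $p$th power of its Ising partition function at inverse temperature $\beta$. This is a standard lattice model of two-dimensional gravity coupled to matter of central charge $p/2$. It has been predicted since the early 1990s that it has a \emph{branched polymer} phase when $p$ is large.

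We prove this prediction and find the limit, as $p\to\infty$, of the temperature at which the phase begins. Let $t_*\approx 0.6124$ be the real root of $t^5+3t^3+2t=2$. If $\tanh\beta>t_*$ and $p$ is large, then the string susceptibility exponent is $1/2$ and $G_n$, rescaled by $n^{-1/2}$, converges to the Brownian continuum random tree. If $\tanh\beta<t_*$ and $p$ is large, then the exponent is $-1/2$, as for uniform maps.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context: matter of central charge greater than one}

Consider a random planar map weighted by the partition function of a critical lattice model of central charge $c$. The total weight of rooted maps of size $n$ is expected to behave like $\mu^n n^{\gs-2}$, where $\gs$ is called the \emph{string susceptibility exponent}. For $c\leq 1$, Knizhnik, Polyakov, and Zamolodchikov~\cite{KPZ} predicted that
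\[
\gs=\frac{c-1-\sqrt{(1-c)(25-c)}}{12}.
\]
For uniform maps (``pure gravity'') one has $c=0$ and $\gs=-1/2$. The formula is not real for $c\in(1,25)$. The usual explanation is that for $c>1$ the surface collapses to a \emph{branched polymer}, meaning that $\gs=1/2$ and that large maps look like the Brownian continuum random tree (CRT) of Aldous~\cite{Aldous}.

A simple way to reach $c>1$ is to place $p$ independent Ising models on the same map. The case $p=1$ was solved by Boulatov and Kazakov~\cite{BK}. For larger $p$ the model has been studied through simulations, series expansions, and solvable approximations~\cite{BJ,BH,ADJT,Wexler,HW,Harris,David}. These works predict a pure gravity phase at high temperature, followed, when $p$ is large enough, by a branched polymer phase. To our knowledge the existence of the latter phase has not been proven for any $p$. The purpose of this paper is to prove it for all large $p$, and to determine asymptotically where one phase gives way to the other.

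\subsection{The multiple Ising model}

Let $\mathcal C_n$ be the set of connected planar maps with $2n$ vertices, all of degree three, and a distinguished half-edge (the root). Loops and multiple edges are allowed. This is the rooted version of the ensemble called model~I in~\cite{HW,Harris}.

Put $t=\tanh\beta\in[0,1)$. An edge set is \emph{even} if every vertex has even degree in it, with loops counted twice. By the high-temperature expansion, the Ising partition function of $G\in\mathcal C_n$ is $2^{2n}(\cosh\beta)^{3n}$ times
\[
I(G)=I_t(G):=\sum_{A\subset E(G)\text{ even}}t^{\#A}.
\]
For $p\in\mathbb N$, define
\begin{equation}\label{eqn-model}
Z_n:=\sum_{G\in\mathcal C_n}I(G)^p,\qquad \mathbb P[G_n=G]:=\frac{I(G)^p}{Z_n},\qquad F(s):=\sum_{n\geq1}Z_ns^{n+2}.
\end{equation}
The power of $s$ is the number of faces. Let $s_c$ be the radius of convergence of $F$.

\begin{defn}\label{def-gamma}
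The model has \emph{string susceptibility exponent} $\gs>-1$ if $F''(s)$ is bounded above and below by positive constants times $(s_c-s)^{-1-\gs}$ as $s\uparrow s_c$.
\end{defn}

This condition is implied by $Z_n\sim A\mu^nn^{\gs-2}$.

\subsection{Basic notations}

The \emph{rank} $r(H)$ of a graph $H$ is its number of edges, minus its number of vertices, plus its number of components. We write $\dist$ for graph distance and $[\zeta^i]f$ for the coefficient of $\zeta^i$ in $f$. The relation $a\preceq b$ means $a\leq Cb$, and $a\asymp b$ means $a\preceq b\preceq a$. The constants in these two relations may depend on $p$ and $t$.

Three parameters appear throughout:
\begin{equation}\label{eqn-parameters}
u:=(1+t)^{-p},\qquad \theta:=\frac{1+t^2}{1+t},\qquad \delta:=\theta^p .
\end{equation}
Let $t_*\approx0.6124$ be the unique real root of $t^5+3t^3+2t=2$. For $t\in(0,1]$,
\begin{equation}\label{eqn-tstar}
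(1+t^2)^3-(1+t)^2\quad\text{has the same sign as}\quad t-t_* .
\end{equation}

\subsection{Main results}

Our first theorem establishes the branched polymer phase.

\begin{thm}\label{thm-polymer}
For each $t_0\in(t_*,1)$ there is a $C_0>0$ such that the following holds whenever $t_0\leq t\leq 1-C_0/p$. There are constants $A,\mu,\kappa>0$, depending on $p$ and $t$, such that
\[
Z_n\sim A\mu^nn^{-3/2}\qquad\text{as }n\to\infty,
\]
and the metric spaces $(V(G_n),\kappa n^{-1/2}\dist)$ converge in law to the CRT for the Gromov--Hausdorff topology.
\end{thm}

Our second theorem shows that the constant $t_*$ cannot be lowered.

\begin{thm}\label{thm-gravity}
For each $t_0\in(0,t_*)$ there is a $p_0$ such that if $p\geq p_0$ and $0\leq t\leq t_0$, then
\[
F''(s)\asymp(s_c-s)^{-1/2}\qquad\text{as }s\uparrow s_c.
\]
In particular $\sum_n nZ_ns_c^n<\infty$. If $t_0$ is smaller than a universal constant, one can take $p_0=1$.
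\end{thm}

Together these determine the exponent for large $p$ at every fixed positive temperature but one.

\begin{cor}\label{cor-diagram}
Fix $t\in[0,1)\setminus\{t_*\}$. For all sufficiently large $p$, the exponent $\gs$ exists and
\[
\gs=\begin{cases}-1/2,&t<t_*,\\ \phantom{-}1/2,&t>t_*.\end{cases}
\]
\end{cor}

We explain informally where $t_*$ comes from. For large $p$, the maps of greatest weight are binary trees with a loop at each leaf. Relative to these, a long cycle costs a factor $u$ and a double edge costs a factor $\delta$. A double edge whose two neighboring edges lie on opposite sides of it can occur along a chain of bridges, but planarity forbids it along a cycle. This limits the paths which lie on cycles to length of order $1/\delta$. Each additional long cycle in a cubic graph brings three such paths, so it has total weight of order $u\delta^{-3}$. By~\eqref{eqn-tstar}, this is small exactly when $t>t_*$.

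\begin{remark}\label{remark-limits}
Our results concern large $p$. A branched polymer phase is predicted in~\cite{David} for every $p>2$, and our estimates do not come close to this. We also do not treat a window around $t_*$ whose width tends to zero as $p\to\infty$, nor the range $t>1-C_0/p$, where a magnetized pure gravity phase is expected. Some upper restriction on $t$ is needed in Theorem~\ref{thm-polymer}, since at $t=1$ the map $G_n$ is uniform. In the setting of Theorem~\ref{thm-gravity} we identify the exponent but not the scaling limit.
\end{remark}

\subsection{Related works}

\subsubsection{Predictions for the multiple Ising model}

The closest works are those of Harris and Wheater~\cite{HW}, who studied the graphs that dominate as $p\to\infty$, and of Harris~\cite{Harris}. The latter solves a truncated model in which only two terms of the Ising free energy are kept. It finds a transition from pure gravity to branched polymers, and estimates that the full model has a branched polymer phase once $p$ exceeds a value between about $13$ and $23$. The idea that the shortest cycles drive the transition comes from these papers. What we add is control of all the other terms, on both sides of $t_*$.

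\subsubsection{Rigorous tree limits}

Bhatia, Gwynne, and Sung~\cite{BGS} proved a CRT limit for a loop-decorated map model of supercritical Liouville quantum gravity, conditioned to be finite. Tree limits for Fortuin--Kasteleyn maps with $q>4$ were obtained by Feng~\cite{Feng} and, in finite volume, in~\cite{OpenAI}. These models come with an exact encoding, and none is known for~\eqref{eqn-model} when $p$ is large.

Cutting a random surface at its narrowest necks is an old method; see~\cite{DFJ}. For maps whose weight factorizes over blocks, the passage from a critical tree of blocks to the CRT is well understood~\cite{Stufler,FS,Salvy}, and Appendix~\ref{sec-crt} follows that approach. The difficulty in our setting is to show that the tree of blocks is in this regime, because the block generating function is not explicit.

\subsubsection{Gasket decompositions}

The decomposition in Section~\ref{sec-gravity} is a version of the gasket decomposition of Borot, Bouttier, and Guitter~\cite{BBG}, with cells having several boundaries as in Borot's stuffed maps~\cite{Borot}. That such cells can drive a transition from $\gs=-1/2$ to $\gs=1/2$ was observed in~\cite{DDSW}. Our cells can have weights exponentially large in $p$, so the argument is not a perturbation of uniform maps. It rests on the a priori bound of Lemma~\ref{lem-apriori}.

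\subsection{Outline}

Section~\ref{sec-prelim} contains two bounds for $I$, the decomposition of a map along its bridges, and the enumerative formulas that we quote.

In Section~\ref{sec-polymer} we prove Theorem~\ref{thm-polymer}. We remove the double edges and the attachment points of bridges from each bridgeless component. We then show that the remaining cubic map loses enough weight to pay for the lengths of its edges (Lemma~\ref{lem-core}).

In Section~\ref{sec-gravity} we prove Theorem~\ref{thm-gravity}. We write the model as a fixed point problem for maps with vertex weights and show that the fixed point map is a contraction all the way up to $s_c$.

Appendix~\ref{sec-crt} contains the comparison between distances in the map and in its tree of blocks.

\section{Preliminaries}\label{sec-prelim}

\subsection{Estimates for even subgraphs}

If the edges of a graph $H$ carry weights $t_e\in[0,1]$, we put $I(H):=\sum_{A\text{ even}}\prod_{e\in A}t_e$.

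\begin{lem}\label{lem-even}
Suppose that all edge weights are at most $t\leq1$.
\begin{enumerate}
\item Adding an edge $e$ does not change $I$ if its endpoints lie in different components. Otherwise it multiplies $I$ by a factor in $[1,1+t_e]$. In particular, $I(H)\leq(1+t)^{r(H)}$.
\item If $H$ has no loops, maximum degree at most three, and no $3$-regular component, then $I(H)\leq(1+t^2)^{r(H)}$.
\end{enumerate}
\end{lem}
\begin{proof}
Adding $e=\{x,y\}$ multiplies $I$ by $1+t_e\langle\sigma_x\sigma_y\rangle$. The Ising correlation $\langle\sigma_x\sigma_y\rangle$ lies in $[0,1]$ and vanishes if $x$ and $y$ are not connected. This gives the first assertion.

For the second, choose a vertex of degree at most two. Deleting it leaves a graph which satisfies the same hypotheses. If its degree is at most one, neither $I$ nor $r$ changes. If its degree is two, its two edges act as a single edge (possibly a loop) of weight at most $t^2$. Now apply the first assertion and induct.
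\end{proof}

\subsection{The bridge decomposition}\label{sec-bridges}

We allow maps to have unpaired half-edges, called \emph{legs}. Legs count towards the degree of a vertex but are ignored by $I$ and $r$. A \emph{planted map} is a connected cubic planar map with exactly one leg. A \emph{block} is a connected cubic planar map with any number of legs and no bridge, and a \emph{planted block} is a block with a distinguished leg. A block $K$ with $\ell=\ell(K)$ legs and rank $r=r(K)$ has
\begin{equation}\label{eqn-counts}
\ell+2r-2\text{ vertices},\qquad \ell+3r-3\text{ edges},\qquad r+1\text{ faces}.
\end{equation}
The only block of rank zero is a vertex with three legs. The only block containing a loop is a loop with one leg.

Set $w(H):=u^{r(H)}I(H)^p$, so that $w\leq1$ by Lemma~\ref{lem-even}. Define
\[
U(z):=\sum_{\text{planted maps }G}w(G)z^{r(G)},\qquad
\Phi(z,y):=\sum_{\text{planted blocks }K}w(K)z^{r(K)}y^{\ell(K)-1}.
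\]
Also let $\Psi(z,y)$ be the sum of $w(K)z^{r(K)}y^{\ell(K)}$ over blocks with a distinguished half-edge, which may or may not be a leg. Then $y\Phi\leq\Psi$ coefficientwise.

A rooted or planted map consists of the block containing its root, with a planted map attached to each remaining leg. Across bridges, $w$ is multiplicative and $r$ is additive. Hence
\begin{equation}\label{eqn-system}
U(z)=\Phi(z,U(z)),\qquad \sum_{n\geq1}Z_n(uz)^{n+1}=\Psi(z,U(z)).
\end{equation}
The loop, the single vertex, and the double edge with two legs give the terms
\begin{equation}\label{eqn-small-blocks}
\Phi(z,y)=z+y^2+2\delta zy+\cdots.
\end{equation}
The factor $2$ appears because the two legs can lie in the same face or in different faces.

There are at most $12^m$ rooted planar maps with $m$ edges~\cite{Tutte}. So there are at most $12^{3r}$ planted maps of rank $r$, and at most $12^{3r}$ rooted cubic maps of rank $r$. Let $z_c$ be the radius of convergence of $U$ and let $y_c:=U(z_c)$. Since $w\leq1$ and $U\geq z+U^2$,
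\begin{equation}\label{eqn-zc}
z_0:=12^{-3}\leq z_c\leq\tfrac14,\qquad y_c\leq1.
\end{equation}

\subsection{Background on maps with vertex weights}\label{sec-boltzmann}

Let $s>0$ and let $\g=(g_j)_{j\geq1}$ be non-negative. For $k\geq1$, let $\mathcal W_k(s,\g)$ be the total weight of rooted planar maps whose root vertex has degree $k$. Here each face has weight $s$ and each non-root vertex of degree $j$ has weight $g_j$. Put $\mathcal W_0:=s$.

Given $S,R\geq0$, write
\[
\rho:=\sqrt R,\qquad c_i^{(k)}:=[\zeta^i]\bigl(S+\rho(\zeta+\zeta^{-1})\bigr)^k .
\]
Let $(S,R)$ be the smallest non-negative solution of
\begin{equation}\label{eqn-RS}
S=\sum_{j\geq1}g_jc_0^{(j-1)},\qquad R=s+\rho\sum_{j\geq1}g_jc_1^{(j-1)} .
\end{equation}
Then $S$ and $R$ are power series in $(s,\g)$ with non-negative coefficients. We will use the classical formulas for pointed disks and for cylinders:
\begin{equation}\label{eqn-disk-cylinder}
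\frac{\partial\mathcal W_k}{\partial s}=c_0^{(k)},\qquad
l\,\frac{\partial\mathcal W_k}{\partial g_l}=\sum_{i\geq1}i\,c_i^{(k)}c_i^{(l)} .
\end{equation}
See~\cite{BDG,BG12} for~\eqref{eqn-RS} and the first formula, and~\cite{BG14} or~\cite[Chapter 3]{Eynard} for the second. They are stated there for the dual maps. As identities between series with non-negative coefficients, they remain valid for numerical values in $[0,\infty]$.

Applying $\zeta\partial_\zeta$ to the definition of $c_i^{(k)}$ gives $ic_i^{(k)}=k\rho\,(c_{i-1}^{(k-1)}-c_{i+1}^{(k-1)})$. Consequently,
\begin{equation}\label{eqn-c-bounds}
c_1^{(k)}\leq k\rho\,c_0^{(k-1)},\qquad \sum_{i\geq1}ic_i^{(k)}\leq k\rho\,(S+2\rho)^{k-1}.
\end{equation}

Finally, set
\[
\alpha_i:=\sum_{j\geq2}(j-1)g_jc_i^{(j-2)}\quad(i=0,1),\qquad \Delta:=1-\alpha_0-\alpha_1 .
\]
Note that $c_0^{(k)}$, $\rho c_1^{(k)}$, and $c_1^{(k)}/\rho$ are the coefficients of $\zeta^0$, $\zeta^{-1}$, and $\zeta^1$ in $(\zeta+S+R/\zeta)^k$. So the Jacobian of the right side of~\eqref{eqn-RS} with respect to $(S,R)$ is
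\begin{equation}\label{eqn-jacobian}
\begin{pmatrix}\alpha_0&\alpha_1/\rho\\ \rho\alpha_1&\alpha_0\end{pmatrix},
\end{equation}
whose eigenvalues are $\alpha_0\pm\alpha_1$.

\section{The branched polymer phase}\label{sec-polymer}

Fix $t_0\in(t_*,1)$ and assume that $t\in[t_0,1)$. The main step towards Theorem~\ref{thm-polymer} is the following convergence statement.

\begin{prop}\label{prop-converge}
There is a $\delta_0=\delta_0(t_0)>0$ such that if $\delta\leq\delta_0$, then $\Psi(z,y)$ is finite on the open set
\[
\mathcal D:=\bigl\{(z,y)\in(0,1)\times(0,\infty):\ 1-2y-\delta z>\tfrac12\delta z_0\bigr\}.
\]
\end{prop}

The coefficient of $\delta z$ in the definition of $\mathcal D$ is $1$, whereas it is $2$ in $\partial_y\Phi=2y+2\delta z+\cdots$. This difference will place $(z_c,y_c)$ inside $\mathcal D$.

\subsection{A bound for cubic cores}

We first choose two constants. For $j\geq3$, let
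\[
f_j(t):=\frac{\log\bigl((1+t^j)/(1+t)\bigr)}{\log\theta}.
\]
This function extends continuously to $[t_0,1]$, with $f_j(1)=j-1$. It increases with $j$. For $t<1$ its limit as $j\to\infty$ is $\log(1+t)/\log\theta^{-1}$, which exceeds $3$ by~\eqref{eqn-tstar}. By compactness, there is a $J$ with $f_J>3$ on $[t_0,1]$. We also have $f_3>1$ on $[t_0,1]$. Hence there is an $\eta\in(0,1/2]$, depending only on $t_0$, such that
\begin{equation}\label{eqn-J-eta}
\frac{1+t^J}{1+t}\leq\theta^{3+\eta},\qquad \frac{1+t^3}{1+t}\leq\theta^{1+\eta},\qquad\forall t\in[t_0,1).
\end{equation}

\begin{lem}\label{lem-core}
Let $H$ be a connected, bridgeless, $3$-regular graph with edge weights $t_e\leq t$. Suppose that $t_et_{e'}\leq t^3$ whenever $e$ and $e'$ are parallel. Let $\Lambda$ be a set of edges, each of weight at most $t^J$. Then
\[
\frac{I(H)}{(1+t)^{r(H)}}\leq\theta^{\#\Lambda+\eta(r(H)-1)} .
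\]
\end{lem}
\begin{proof}
Write $\widehat I(C):=I(C)(1+t)^{-r(C)}$. Since $H$ is cubic and bridgeless, it has no loops. If $\Lambda$ is empty, we delete one edge and apply both parts of Lemma~\ref{lem-even} to get $\widehat I(H)\leq\theta^{r(H)-1}$. Assume from now on that $\Lambda\neq\emptyset$.
\medskip

\noindent\textit{Step 1: deleting $\Lambda$.}
For a component $C$ of $H-\Lambda$, let $v_C$ be its number of vertices, and let $m_C$ be the number of half-edges of $\Lambda$ incident to it. Since $H$ is bridgeless, $m_C\geq2$. Moreover,
\[
r(C)=1+\frac{v_C-m_C}{2},\qquad \sum_C\frac{m_C}{2}=\#\Lambda,\qquad \sum_C\frac{v_C}{2}=r(H)-1.
\]
Put the edges of $\Lambda$ back one at a time. Exactly $1+\sum_C(m_C/2-1)$ of them close a cycle. By Lemma~\ref{lem-even} and~\eqref{eqn-J-eta}, each of these multiplies $\widehat I$ by at most $\theta^{3+\eta}$, and the others leave it unchanged. So it is enough to show that each component satisfies
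\begin{equation}\label{eqn-component}
\widehat I(C)\,\theta^{(3+\eta)(m_C/2-1)}\leq\theta^{m_C/2+\eta v_C/2}.
\end{equation}

\noindent\textit{Step 2: bounding a component.}
By Lemma~\ref{lem-even}, $\widehat I(C)\leq\theta^{r(C)}$. With this bound, the exponent on the left side of~\eqref{eqn-component} exceeds the one on the right side by
\[
(1-\eta)\,r(C)+m_C-3.
\]
This is non-negative if $m_C\geq3$, and also if $m_C=2$ and $r(C)\geq2$.

In the remaining case, $m_C=2$ and $r(C)=v_C/2=1$, so $C$ is a pair of parallel edges. Then $\widehat I(C)\leq(1+t^3)/(1+t)\leq\theta^{1+\eta}$, which is~\eqref{eqn-component}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-converge}}

By~\eqref{eqn-counts}, the number of choices of root in a block is at most linear in $\ell$ and $r$. Since $\mathcal D$ is open, it suffices to prove convergence of the sum over unrooted blocks. We may also discard two blocks: the single vertex, and two vertices joined by three edges. Fix $(z,y)\in\mathcal D$ and put $\phi:=2y+\delta z$.
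\medskip

\noindent\textit{Step 1: reduction to the core.}
A \emph{bubble} of a block $K$ is a pair of vertices, neither carrying a leg, which are joined by exactly two edges. Distinct bubbles are disjoint. The two edges leaving a bubble lie on the same side of it, since otherwise they would be bridges.

Replace each bubble, and each vertex carrying a leg, by a mark in the interior of an edge. There are three kinds of marks: a leg to the left, a leg to the right, and a bubble. The result is either a marked circle or a bridgeless cubic map $H$, the \emph{core}, with a word in these three letters written along each edge. These data determine $K$. Two parallel edges of $H$ cannot both carry the empty word, because they would have formed a bubble.

Consider an edge $e$ whose word has $j$ letters, $b$ of which are bubbles. If an even subgraph of $K$ traverses the corresponding chain, the chain contributes $t^{j+1}(2t)^b$. If it does not, the chain contributes $(1+t^2)^b$. So we give $e$ the weight
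\[
t_e:=t^{j+1}\Bigl(\frac{2t}{1+t^2}\Bigr)^b\leq t^{j+1}.
\]
If $B$ is the total number of bubbles, then $I(K)=(1+t^2)^BI(H)$ and $r(K)=r(H)+B$. Therefore
\begin{equation}\label{eqn-core-weight}
w(K)z^{r(K)}y^{\ell(K)}=\Bigl(\frac{I(H)}{(1+t)^{r(H)}}\Bigr)^pz^{r(H)}\,y^{\ell(K)}(\delta z)^B .
\end{equation}
Thus the three letters have weights $y$, $y$, and $\delta z$, which sum to $\phi<1$. In the same way, the blocks which reduce to a circle contribute at most $2^p/(1-\phi)<\infty$.
\medskip

\noindent\textit{Step 2: summing over cores.}
Let $\Lambda$ be the set of edges of $H$ whose words have at least $J$ letters. The hypotheses of Lemma~\ref{lem-core} hold, so the first factor on the right side of~\eqref{eqn-core-weight} is at most $\delta^{\#\Lambda+\eta(r(H)-1)}$.

The sum of the weights of the possible words is at most $J$ for an edge outside $\Lambda$. It is at most $(1-\phi)^{-1}\leq2/(\delta z_0)$ for an edge in $\Lambda$. The powers $\delta^{\#\Lambda}$ and $\delta^{-\#\Lambda}$ cancel.

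There are at most $12^{3r}$ cores of rank $r$, and each has fewer than $3r$ edges and hence at most $2^{3r}$ choices of $\Lambda$. The total is therefore at most
\[
\sum_{r\geq2}\bigl(24(J+2/z_0)\bigr)^{3r}\delta^{\eta(r-1)},
\]
which is finite once $\delta$ is small enough, depending only on $t_0$. \qed

\subsection{Proof of Theorem~\ref{thm-polymer}}\label{sec-polymer-proof}

For $t\geq1/2$ we have $\log\theta^{-1}\geq(1-t)/5$. So we can choose $C_0$ such that $p(1-t)\geq C_0$ implies $\delta\leq\delta_0$.
\medskip

\noindent\textit{Step 1: the critical point lies in $\mathcal D$.}
For $0<z<z_c$, differentiating~\eqref{eqn-system} gives $U'=\partial_z\Phi+U'\partial_y\Phi$. Hence $\partial_y\Phi(z,U(z))<1$. By~\eqref{eqn-small-blocks} and monotone convergence, $2y_c+2\delta z_c\leq1$. With~\eqref{eqn-zc} this yields
\[
1-2y_c-\delta z_c\geq\delta z_c\geq\delta z_0 .
\]
By Proposition~\ref{prop-converge}, both $\Phi$ and $\Psi$ converge in a neighborhood of $(z_c,y_c)$.

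If $\partial_y\Phi(z_c,y_c)<1$, the implicit function theorem would extend $U$ analytically past $z_c$, contrary to Pringsheim's theorem. So
\begin{equation}\label{eqn-critical}
\Phi(z_c,y_c)=y_c,\qquad \partial_y\Phi(z_c,y_c)=1 .
\end{equation}
The series $\Phi$ has non-negative coefficients, is nonlinear in $y$, and satisfies $\Phi(0,y)=y^2$. Moreover $[z^N]U>0$ for all $N\geq1$. Under these conditions, \eqref{eqn-critical} at an interior point of the domain of convergence implies, by~\cite[Theorem VII.3]{FlS}, that for some $a>0$,
\begin{equation}\label{eqn-planted}
\pi_N:=y_c^{-1}z_c^N\,[z^N]U\sim aN^{-3/2}.
\end{equation}
Note that $\pi$ is a probability distribution on $\mathbb N$.
\medskip

\noindent\textit{Step 2: from planted maps to rooted maps.}
By~\eqref{eqn-system},
\[
Z_n(uz_c)^{n+1}=\sum_Kw(K)z_c^{r(K)}y_c^{\ell(K)}\,\pi^{*\ell(K)}_{n+1-r(K)},
\]
where the sum is over blocks with a distinguished half-edge and $\pi^{*\ell}$ is the $\ell$-fold convolution.

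For $N\geq1$ we have $\pi^{*\ell}_N\preceq\ell^{5/2}N^{-3/2}$, since one of the $\ell$ summands must be at least $N/\ell$. For fixed $\ell\geq1$ we have $\pi_N^{*\ell}\sim\ell aN^{-3/2}$, with the main contribution coming from configurations in which all summands but one stay bounded. Since $\Psi$ converges near $(z_c,y_c)$, the blocks with $r(K)>n/2$ contribute an exponentially small amount, and dominated convergence applies to the rest. We obtain
\[
Z_n(uz_c)^{n+1}\sim a\,y_c\,\partial_y\Psi(z_c,y_c)\,n^{-3/2}.
\]

The same computation shows that $G_n$ consists of one large planted map together with a remainder whose size is tight. Given the remainder, the large planted map has probability proportional to $w$ among planted maps of its rank. Proposition~\ref{prop-crt} in Appendix~\ref{sec-crt} shows that such planted maps converge to the CRT. This completes the proof. \qed

\section{The pure gravity phase}\label{sec-gravity}

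Fix $t_0\in(0,t_*)$ and assume that $t\in[0,t_0]$. We will express the model in terms of the maps of Section~\ref{sec-boltzmann}, with vertex weights $\g(s)$ which solve a fixed point equation. Theorem~\ref{thm-gravity} will follow from the next proposition, in which $\Delta(s)$ denotes the value of $\Delta$ at $(s,\g(s))$.

\begin{prop}\label{prop-gap}
If $p$ is large enough, depending only on $t_0$, then as $s\uparrow s_c$,
\[
\Delta(s)\asymp(s_c-s)^{1/2}\qquad\text{and}\qquad F''(s)\asymp\Delta(s)^{-1}.
\]
If $t_0$ is smaller than a universal constant, this holds for every $p\in\mathbb N$.
\end{prop}

\subsection{The gasket decomposition}

For a block $K$, define
\[
\omega(K):=\sum_{\substack{A_1,\dots,A_p\text{ even}\\ A_1\cup\dots\cup A_p=E(K)}}t^{\#A_1+\dots+\#A_p}.
\]
The single vertex has $\omega=1$. A union of even subgraphs has no bridge. So for any map $H$ of maximum degree three, $I(H)^p$ is the sum, over bridgeless spanning subgraphs of $H$, of the product of $\omega$ over the components. We call these components \emph{cells}. We regard each cell as a block, whose legs are the half-edges at its vertices that it does not use.

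A \emph{$k$-disk} is a rooted planar map $D$ whose root vertex $o$ has degree $k$ and whose other vertices have degree three. Let $W_k(s)$ be the sum of $I(D-o)^ps^{\#\text{faces}}$ over $k$-disks, and put $W_0(s):=s$.

Erasing the root vertex of a $2$-disk produces a rooted cubic map, except when the disk is a single loop. By Lemma~\ref{lem-even}, we therefore have, coefficientwise,
\begin{equation}\label{eqn-W2}
uF(s)\leq W_2(s)-s^2\leq F(s).
\end{equation}
We also have $W_1(s)=sU(s/u)$. Joining two $1$-disks at their roots shows that $W_1^2\leq sW_2$. Hence $W_1$ and $W_2$ are finite for $s<s_c$, and~\eqref{eqn-zc} gives
\begin{equation}\label{eqn-sc}
s_c\leq u/4 .
\end{equation}

Now expand $I(D-o)^p$ into cells. The \emph{outer face} of a cell is the face which contains $o$, and its other faces are \emph{inner}. An inner face with $k\geq1$ legs is filled by a $k$-disk, which is obtained by collapsing the complement of that face to a point. An inner face with no legs is a face of $D$.

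Collapse each outermost cell, together with the contents of its inner faces, to a single vertex. The result is an arbitrary rooted planar map with root degree $k$. The construction is reversible, because rooted maps have no nontrivial automorphisms, so a first half-edge can be chosen canonically at each vertex and in each face. Thus
\begin{equation}\label{eqn-fixed}
W_k(s)=\mathcal W_k(s,\g(s)),\qquad \g(s)=\mathcal T(s,\g(s)),
\end{equation}
where
\begin{equation}\label{eqn-T}
\mathcal T_l(s,\g):=\sum_{K:\,\ell_{f_0}=l}\omega(K)\prod_{f\neq f_0}\mathcal W_{\ell_f}(s,\g).
\end{equation}
The sum is over planted blocks, $f_0$ is the face containing the distinguished leg, and $\ell_f$ is the number of legs in the face $f$. The product has $r(K)$ factors.

The single vertex shows that $g_3(s)\geq1$. Since each configuration has finitely many levels of nested cells, $\g(s)$ is the increasing limit of the iterates of $\mathcal T(s,\cdot)$ started from $0$.

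\subsection{A priori bounds}

Define
\[
\Gamma:=\tfrac12\bigl(1+u^{1/3}\bigr)\in[\tfrac12,1],\qquad \|\g\|:=\sum_{l\geq1}|g_l|\Gamma^l .
\]

\begin{defn}
A pair $(s,\g)$ is \emph{good} if $s\leq u$ and the corresponding solution of~\eqref{eqn-RS} satisfies $2\rho\leq u^{1/3}$ and $S+2\rho\leq\Gamma$.
\end{defn}

The next lemma uses only the positivity of the weights, the bound $g_3\geq1$, and~\eqref{eqn-sc}.

\begin{lem}\label{lem-apriori}
For $0<s<s_c$, we have $\Delta>0$ at $(s,\g(s))$, and
\begin{equation}\label{eqn-apriori}
2S+2\rho\leq1-\Delta,\qquad 2\rho^3\leq s-R\Delta.
\end{equation}
In particular, $(s,\g(s))$ is good.
\end{lem}
\begin{proof}
By~\eqref{eqn-disk-cylinder} and~\eqref{eqn-fixed}, we have $W_1'\geq S$ and $W_2'\geq S^2+2R$. So $S$ and $R$, which are power series in $s$ with non-negative coefficients, converge for $s<s_c$. Their derivatives $S'$ and $R'$ are then finite as well.

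Put $X:=\rho S'+R'$. Differentiating~\eqref{eqn-RS} and using~\eqref{eqn-jacobian} gives
\begin{equation}\label{eqn-X}
X=1+(\alpha_0+\alpha_1)X+\rho\sum_jg_j'\bigl(c_0^{(j-1)}+c_1^{(j-1)}\bigr).
\end{equation}
As $X$ is finite, $\Delta>0$. Since $g_3\geq1$, we have $\alpha_0\geq2S$ and $\alpha_1\geq2\rho$. This gives the first inequality in~\eqref{eqn-apriori}.

By~\eqref{eqn-RS} and~\eqref{eqn-c-bounds}, $R\leq s+R\alpha_0$. Hence $s\geq R(\alpha_1+\Delta)\geq2\rho^3+R\Delta$, which is the second inequality. Together with~\eqref{eqn-sc}, these bounds give $2\rho\leq u^{1/3}$ and $S+2\rho\leq\frac12+\rho\leq\Gamma$.
\end{proof}

We next bound the total weight of the cells. Write $\sum^*$ for a sum over all planted blocks other than the single vertex and the loop.

\begin{lem}\label{lem-cells}
If $p$ is large enough, depending only on $t_0$, then there is a $\lambda>1$ such that
\begin{equation}\label{eqn-cells}
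{\sum_K}^*\omega(K)u^{r}\Gamma^{\ell}\lambda^{\ell+r}<\infty
\qquad\text{and}\qquad
{\sum_K}^*\ell\,\omega(K)u^{r}\Gamma^{\ell}\leq\tfrac12u^{1/3},
\end{equation}
where $r=r(K)$ and $\ell=\ell(K)$. There is a universal $t_1>0$ such that for $t\leq t_1$ this holds for every $p$.
\end{lem}
\begin{proof}
Let $M>1$ satisfy $Mt\leq1$. Each term in the definition of $\omega(K)$ uses every edge of $K$. The blocks in $\sum^*$ satisfy the hypotheses of the second part of Lemma~\ref{lem-even}. Therefore
\begin{equation}\label{eqn-tilt}
\omega(K)u^r\leq M^{-\#E(K)}I_{Mt}(K)^pu^r\leq M^{-\#E(K)}\delta_M^r,\qquad \delta_M:=\Bigl(\frac{1+M^2t^2}{1+t}\Bigr)^p.
\end{equation}
For these blocks, $\#E(K)\geq\max(\ell,r)$.

If we erase all vertices which carry a non-distinguished leg, we obtain a planted map with $3r-2$ edges. Each erased leg can lie on either side of its edge. So for $r\geq1$ and $0<y<1/2$,
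\begin{equation}\label{eqn-entropy}
\sum_{K:\,r(K)=r}y^{\ell(K)}\leq\Bigl(\frac{12}{1-2y}\Bigr)^{3r}.
\end{equation}

\noindent\textit{Case 1: small $t$.}
Let $M$ be a large universal constant. Choose $t_1>0$ so that $1+M^2t^2\leq(1+t)^{2/3}$ for $t\leq t_1$. For such $t$ we have $Mt\leq1$ and $\delta_M\leq u^{1/3}\leq1$.

Take $\lambda=2$ and $y=2M^{-1/2}$. Using $\Gamma\leq1$ and $M^{-\#E(K)}\leq M^{-(\ell+r)/2}$, we see that the first sum in~\eqref{eqn-cells} is at most
\[
u^{1/3}\sum_{r\geq1}y^r\Bigl(\frac{12}{1-2y}\Bigr)^{3r}.
\]
This is at most $\frac12u^{1/3}$ if $M$ is large enough. Since $\ell\leq2^\ell$, the second bound in~\eqref{eqn-cells} follows.
\medskip

\noindent\textit{Case 2: $t_1\leq t\leq t_0$.}
By~\eqref{eqn-tstar} and compactness, there are $M>1$ and $\ep>0$, depending only on $t_0$, such that $1+M^2t^2\leq(1-\ep)(1+t)^{2/3}$ on $[t_1,t_0]$. Then $Mt\leq1$ and $\delta_M\leq(1-\ep)^pu^{1/3}$.

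Fix $\lambda\in(1,M)$. As $p\to\infty$ we have $\Gamma\to1/2$, uniformly for $t\in[t_1,t_0]$. So for large $p$, the number $y=\lambda\Gamma/M$ is bounded away from $1/2$ from below. By~\eqref{eqn-tilt} and~\eqref{eqn-entropy}, the first sum in~\eqref{eqn-cells} is at most $\sum_{r\geq1}(C\delta_M)^r$, where $C=C(t_0)$. For large $p$ this is at most $2C(1-\ep)^pu^{1/3}$. Since $\ell\lambda^{-\ell}$ is bounded, the second bound in~\eqref{eqn-cells} holds for large $p$.
\end{proof}

For the rest of this section we assume that~\eqref{eqn-cells} holds.

\begin{lem}\label{lem-contract}
There is a constant $B=B(p,t)\in(0,\infty)$ with the following property. Let $(s,\g)$ be good, and let a dot denote the derivative in a non-negative direction $(\ep,\h)$. Then for all $k\geq0$,
\begin{equation}\label{eqn-W-bounds}
\mathcal W_k\leq u\Gamma^k,\qquad \dot{\mathcal W}_k\leq\Gamma^k\bigl(\ep+u^{2/3}k\|\h\|\bigr),
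\end{equation}
and
\begin{equation}\label{eqn-contract}
\|\mathcal T\|\leq B,\qquad \|\dot{\mathcal T}\|\leq B\ep+\tfrac12\|\h\|.
\end{equation}
\end{lem}
\begin{proof}
We have $c_0^{(k)}\leq\Gamma^k$, and $c_0^{(k)}$ increases with $s$. Integrating the first formula in~\eqref{eqn-disk-cylinder} gives $\mathcal W_k\leq s\Gamma^k\leq u\Gamma^k$. By~\eqref{eqn-c-bounds} and $\Gamma\geq1/2$,
\[
\sum_{i\geq1}ic_i^{(k)}c_i^{(l)}\leq kl\rho^2\Gamma^{k+l-2}\leq kl\,u^{2/3}\Gamma^{k+l}.
\]
With~\eqref{eqn-disk-cylinder}, this proves~\eqref{eqn-W-bounds}.

Substituting these bounds in~\eqref{eqn-T} yields $\|\mathcal T\|\leq\sum_K\omega(K)u^r\Gamma^\ell$ and
\[
\|\dot{\mathcal T}\|\leq\sum_K\omega(K)u^{r-1}\Gamma^\ell\sum_{f\neq f_0}\bigl(\ep+u^{2/3}\ell_f\|\h\|\bigr).
\]
The bound for $\|\mathcal T\|$ and the coefficient of $\ep$ are finite by~\eqref{eqn-cells}. The single vertex and the loop have no legs outside $f_0$, so they do not contribute to the coefficient of $\|\h\|$. That coefficient is therefore at most $u^{-1/3}\sum^*\ell\,\omega(K)u^r\Gamma^\ell\leq\frac12$.
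\end{proof}

\subsection{Proof of Proposition~\ref{prop-gap} and Theorem~\ref{thm-gravity}}

Throughout Steps 1, 2, and 4 we take $s\in[s_c/2,s_c)$, and all implicit constants are uniform in $s$. On this interval $R\geq s$ and $S\geq2R$, so $S\asymp\rho\asymp1$.
\medskip

\noindent\textit{Step 1: the first derivatives are bounded.}
By Lemmas~\ref{lem-apriori} and~\ref{lem-contract}, $\|\g(\sigma)\|\leq B$ for all $\sigma<s_c$. Each $g_l$ is a power series with non-negative coefficients, so $\|\g'(s)\|$ and $\|\g''(s)\|$ are finite. Differentiating~\eqref{eqn-fixed} and applying~\eqref{eqn-contract} gives $\|\g'\|\leq B+\frac12\|\g'\|$. Hence $\|\g'\|\leq2B$, and by~\eqref{eqn-W-bounds},
\[
W_k'\preceq(k+1)\Gamma^k.
\]
We insert this into~\eqref{eqn-T} and use the exponential moment in~\eqref{eqn-cells}. This gives, for every fixed $m\in\mathbb N$,
\begin{equation}\label{eqn-moments}
\sum_ll^m\,(g_l+g_l')\,\Gamma^l\preceq1 .
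\end{equation}

\noindent\textit{Step 2: a differential inequality for $\Delta$.}
By~\eqref{eqn-X} and~\eqref{eqn-moments}, we have $\Delta X\asymp1$. Thus $S'+\rho'\asymp1/\Delta$. Each $c_i^{(k)}$ is a homogeneous polynomial of degree $k$ in $(S,\rho)$ with non-negative coefficients. So
\begin{equation}\label{eqn-c-derivative}
0\leq\bigl(c_i^{(k)}\bigr)'\leq k\Bigl(\frac{S'}{S}+\frac{\rho'}{\rho}\Bigr)c_i^{(k)}\preceq\frac{k}{\Delta}\,c_i^{(k)} .
\end{equation}
Combined with~\eqref{eqn-moments}, this shows that $\alpha_0'+\alpha_1'\preceq1/\Delta$. The terms with $j=3$ show that $\alpha_0'+\alpha_1'\geq2S'+2\rho'$. Therefore $-\Delta'\asymp1/\Delta$. Writing $\Delta_*:=\lim_{s\uparrow s_c}\Delta(s)$, we obtain
\begin{equation}\label{eqn-Delta}
\Delta(s)^2-\Delta_*^2\asymp s_c-s .
\end{equation}

\noindent\textit{Step 3: $\Delta_*=0$.}
Suppose that $\Delta_*>0$, and let $\g^*:=\g(s_c)$. By monotone convergence, $\|\g^*\|\leq B$ and $\g^*=\mathcal T(s_c,\g^*)$, and~\eqref{eqn-apriori} holds at $(s_c,\g^*)$ with $\Delta=\Delta_*$. So at this point the inequalities $s\leq u$, $2\rho\leq u^{1/3}$, and $S+2\rho\leq\Gamma$ are all strict.

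Since $S+2\rho<\Gamma$, the right side of~\eqref{eqn-RS} is continuously differentiable in $(S,R,s,\g)$ near this point, with respect to the norm $\|\cdot\|$ on $\g$. Its Jacobian~\eqref{eqn-jacobian} has spectral radius $1-\Delta_*<1$. The implicit function theorem provides a nearby positive solution of~\eqref{eqn-RS} for all nearby $(s,\g)$, and this solution dominates the smallest one. Thus every $(s,\g)\geq(s_c,\g^*)$ which is sufficiently close to $(s_c,\g^*)$ is good.

For small $\ep>0$, let
\[
\mathcal B:=\{\g\geq\g^*:\ \|\g-\g^*\|\leq2B\ep\}.
\]
For $\g\in\mathcal B$, we integrate~\eqref{eqn-contract} along the segment from $(s_c,\g^*)$ to $(s_c+\ep,\g)$ to get
\[
\|\mathcal T(s_c+\ep,\g)-\g^*\|\leq B\ep+\tfrac12\cdot2B\ep=2B\ep .
\]
So the increasing map $\mathcal T(s_c+\ep,\cdot)$ preserves $\mathcal B$. Its iterates started from $0$ are dominated by its iterates started from $\g^*$, and it follows that $\g(s_c+\ep)\in\mathcal B$. By~\eqref{eqn-W-bounds}, $W_2(s_c+\ep)<\infty$. In view of~\eqref{eqn-W2}, this contradicts the definition of $s_c$.

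Hence $\Delta_*=0$, and~\eqref{eqn-Delta} gives $\Delta(s)\asymp(s_c-s)^{1/2}$.
\medskip

\noindent\textit{Step 4: the second derivative.}
By~\eqref{eqn-disk-cylinder} and~\eqref{eqn-fixed},
\begin{equation}\label{eqn-W-prime}
W_k'=c_0^{(k)}+\sum_{l\geq1}\frac{g_l'}{l}\sum_{i\geq1}ic_i^{(k)}c_i^{(l)} .
\end{equation}
Every term on the right is increasing in $s$. So
\[
W_2''\geq(S^2+2R)'\asymp1/\Delta.
\]
For the upper bound, we differentiate~\eqref{eqn-W-prime}. The terms containing $g_l''$ are bounded as in~\eqref{eqn-W-bounds}, and the others by~\eqref{eqn-c-derivative} and~\eqref{eqn-moments}. For a constant $C$ independent of $s$ and $k$, this gives
\begin{equation}\label{eqn-W-second}
W_k''\leq\Gamma^k\Bigl(\frac{Ck^2}{\Delta}+u^{2/3}k\|\g''\|\Bigr).
\end{equation}
Now differentiate $\g(s)=\mathcal T(s,\g(s))$ twice, using~\eqref{eqn-T}. The terms in which two different factors are differentiated have bounded total norm, by Step 1 and~\eqref{eqn-cells}. In the other terms we use~\eqref{eqn-W-second}. The resulting coefficient of $\|\g''\|$ is the same sum as in the proof of Lemma~\ref{lem-contract}, so
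\[
\|\g''\|\leq C'/\Delta+\tfrac12\|\g''\|.
\]
Since $\|\g''\|$ is finite, $\|\g''\|\preceq1/\Delta$. By~\eqref{eqn-W-second}, $W_2''\preceq1/\Delta$.

As $\Delta\to0$, \eqref{eqn-W2} now shows that $F''\asymp1/\Delta$. This proves Proposition~\ref{prop-gap}. Theorem~\ref{thm-gravity} follows, the finiteness of $\sum_nnZ_ns_c^n$ being a consequence of the integrability of $(s_c-s)^{-1/2}$. \qed

\appendix
\section{Convergence of planted maps to the CRT}\label{sec-crt}

We work under the hypotheses of Theorem~\ref{thm-polymer}, and we use only Step 1 of Section~\ref{sec-polymer-proof}. Let $\widehat G_N$ be a planted map of rank $N$, sampled with probability proportional to $w$.

\begin{prop}\label{prop-crt}
There is a $\kappa>0$ such that $(V(\widehat G_N),\kappa N^{-1/2}\dist)$ converges in law to the CRT for the Gromov--Hausdorff topology.
\end{prop}

The input is the following theorem of Broutin and Marckert~\cite{BM}. Consider uniform plane trees with $m\to\infty$ nodes and prescribed numbers of nodes of each out-degree. Assume that the empirical law of the out-degrees converges, together with its second moment, to a law with mean one and variance $\sigma^2\in(0,\infty)$. Assume also that the largest out-degree is $o(m^{1/2})$. Then these trees, with distances multiplied by $\sigma m^{-1/2}$, converge in law to the CRT (coded by twice a Brownian excursion) for the Gromov--Hausdorff topology.

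\begin{proof}[Proof of Proposition~\ref{prop-crt}]
\textit{Step 1: the tree of blocks.}
Let $K$ be a random planted block with law $w(K)z_c^{r(K)}y_c^{\ell(K)-2}$. By~\eqref{eqn-critical}, this is a probability distribution and $\mathbb E[\ell(K)-1]=1$. The variable $\ell(K)$ is not constant. Since $\Phi$ converges near $(z_c,y_c)$, the number of vertices of $K$ has an exponential moment.

Form a Galton--Watson tree $\tau$ in which each node carries an independent copy of $K$ and has $\ell(K)-1$ children. Gluing the blocks along their legs produces a given planted map $G$ with probability $w(G)z_c^{r(G)}/y_c$. So $\widehat G_N$ is obtained by conditioning on the event $E_N$ that the ranks sum to $N$. By~\eqref{eqn-planted}, $\mathbb P[E_N]\asymp N^{-3/2}$. In particular, any event whose unconditioned probability decays faster than every power of $N$ is negligible given $E_N$.

On $E_N$, the number $m$ of nodes is at most $2N$. In depth-first order, the blocks are the first $m$ terms of an i.i.d.\ sequence. Outside a negligible event, each of the first $2N$ terms has at most $(\log N)^2$ vertices, and so $m\geq N/(\log N)^2$. Any fixed function of $K$ which grows at most polynomially in the size of $K$ has moments of all orders. Outside a negligible event, its average over the first $j$ terms is therefore within any fixed $\ep>0$ of its mean, simultaneously for all $j\geq N^{1/2}$.

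Hence, given $E_N$, we have $m/N\to1/\mathbb E[r(K)]$ in probability, and the out-degrees of $\tau$ satisfy the hypotheses of the theorem above in probability. The event $E_N$ depends only on the multiset of blocks. Given this multiset, $\tau$ is uniform among plane trees with the corresponding out-degrees. So a constant multiple of $N^{-1/2}\tau$ converges to the CRT. In particular, the height of $\tau$ divided by $N^{1/2}$ is tight.
\medskip

\noindent\textit{Step 2: comparing distances.}
For a node $x$ in generation $|x|$, let $L(x)$ be the distance in the map from the vertex carrying the root leg to the vertex carrying the distinguished leg of the block at $x$.

Let $\xi_1,\xi_2,\dots$ be i.i.d., with $\mathbb P[\xi_1=j]$ equal to the expected number of non-distinguished legs of $K$ whose vertex lies at distance $j-1$ from that of the distinguished leg. These probabilities sum to one and have an exponential tail. Put $\bar\xi:=\mathbb E[\xi_1]\geq1$.

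Distances add across bridges. So in the unconditioned tree, the branching property gives, for every set $A\subset\mathbb R$,
\[
\mathbb E\bigl[\#\{x:|x|=h,\ L(x)\in A\}\bigr]=\mathbb P[\xi_1+\dots+\xi_h\in A].
\]
Fix $\ep>0$. By Bernstein's inequality and a union bound over $h\leq2N$, outside a negligible event every node of generation at most $2N$ satisfies
\[
\bigl|L(x)-\bar\xi\,|x|\bigr|\leq\ep\max\bigl(|x|,N^{1/4}\bigr).
\]

Let $v$ and $v'$ be vertices of the blocks at $x$ and $x'$, and let $x''$ be the last common ancestor of $x$ and $x'$. Then $\dist(v,v')$ differs from $L(x)+L(x')-2L(x'')$ by at most a universal constant times the size of the largest block. That size is at most $(\log N)^2$.

Since $\ep$ is arbitrary and the height of $\tau$ is of order $N^{1/2}$, the correspondence between the vertices of $\widehat G_N$ and the nodes of $\tau$, with tree distances multiplied by $\bar\xi$, has distortion $o(N^{1/2})$ in probability. The proposition now follows from Step 1.
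\end{proof}

\end{document}
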